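\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\Mult}{\mathsf{Mult}}
\newcommand{\Prec}{\mathsf{Prec}}
\newcommand{\Solve}{\mathsf{Solve}}
\newcommand{\List}{\mathsf{List}}
\newcommand{\Update}{\mathsf{Update}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\title{A deterministic nearly linear time algorithm for least squares\\ with two unknowns per equation}
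\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic row-action algorithm for linear systems $Ax=b$ with at most two unknowns in each equation. The coefficients are arbitrary complex numbers, and the system may be inconsistent or rank deficient. For $m$ equations, the algorithm finds a least-squares solution up to relative error $\eps$ in $m(\log m)^{O(1)}\log(1/\eps)$ arithmetic operations, whatever the condition number of $A$. The published nearly linear time algorithms are randomized, and they either require diagonal dominance or have a running time that grows with the condition number. The same bound for three unknowns per equation would give a nearly linear time solver for all linear systems.

The proof has two parts. First, we construct a sparse change of variables after which the randomized Kaczmarz method runs in nearly linear time. Second, we replace its random choices by a data structure that learns where the large residuals are. The cost of learning is bounded by counting products of the reflections generated by the rows.
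\end{abstract}

\section{Introduction}

Row-action methods solve a linear system $Ax=b$ by working with one equation at a time. The best known is due to Kaczmarz \cite{Kac}. If $a_1,\dots,a_m$ are the rows of $A$, its step is
\begin{equation}\label{eq:kac}
x_{k+1}=x_k+\alpha\,\frac{b_{i_k}-a_{i_k}x_k}{\|a_{i_k}\|^2}\,a_{i_k}^* .
\end{equation}
This is a projection when $\alpha=1$ and a reflection when $\alpha=2$. Strohmer and Vershynin \cite{SV} showed that, on a consistent system, projections with suitably random indices $i_k$ reach relative error $\eps$ in $O(\kappa_s^2(A)\log(1/\eps))$ steps. Here $\kappa_s(A)=\|A\|_F/\sigma_{\min}(A)$ is the scaled condition number.

It is natural to ask whether a deterministic algorithm can do as well. Sun and Ye \cite{SY} proved that the cyclic order can be slower by a factor quadratic in the dimension, and they asked whether other deterministic methods close the gap. Shao \cite{Shao} proposed to run through the rows cyclically with reflections and to average the iterates; Steinerberger \cite{Ste} had studied the randomized counterpart. Shao's algorithm takes $O(m\eta(A)\log(1/\eps))$ steps, where $\eta(A)$ is the inverse eigengap of the product of the $m$ reflections. This quantity can be of order $\kappa^2(A)$, the squared condition number. The algorithm does not solve least-squares problems, which were left open in \cite{Shao}.

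The question matters most where the randomized method is nearly optimal. Kelner, Orecchia, Sidford and Zhu \cite{KOSZ} showed that randomized Kaczmarz, in coordinates given by a spanning tree, solves graph Laplacian systems in nearly linear time. These are the least-squares problems whose equations have the form $x_u-x_v=b_e$, with weights. In this paper we treat all equations $\alpha_ex_u+\beta_ex_v=b_e$ with complex coefficients. This class also contains the systems that arise in flows with gains and losses \cite{DS} and those given by magnetic Laplacians, that is, connection Laplacians with complex phases \cite{KLPSS}.

\subsection{Our results}

We call $A\in\C^{m\times n}$ a \emph{two-variable matrix} if each row has at most two nonzero entries and no column is zero. It is \emph{balanced} if, in each row with two nonzero entries, these have the same modulus. The notation $\Ot(\cdot)$ hides a fixed power of $\log m$ and nothing else. We count exact arithmetic operations.

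\begin{thm}\label{thm:main}
Let $A$ be an $m\times n$ two-variable matrix and let $0<\eps\le 1/2$. Each of the following problems can be solved deterministically in $\Ot(m\log(1/\eps))$ operations.
\begin{enumerate}
\item[(a)] Given $b$ and $x_0$, let $x_*$ be the minimizer of $\|Ax-b\|$ nearest to $x_0$. Find $\tilde x$ with $\tilde x-x_*\perp\ker A$ and
\[
\|A(\tilde x-x_*)\|\le\eps\|A(x_0-x_*)\|.
\]
\item[(b)] Given a consistent system $A^*z=c$ and a vector $z_0$, let $z_*$ be the solution nearest to $z_0$. Find $\tilde z$ with $\|\tilde z-z_*\|\le\eps\|z_0-z_*\|$.
\end{enumerate}
\end{thm}

The number two cannot be raised without solving all linear systems in nearly linear time; see Proposition~\ref{prop:three}.

\subsubsection{A change of variables}

The first part of the proof removes the condition number.

\begin{thm}\label{thm:coord}
Let $A$ be a two-variable matrix with full column rank. In $\Ot(m)$ operations one can compute deterministically an invertible matrix $P$, with $O(\log^2m)$ nonzero entries per row, such that
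\[
\sigma_{\min}(AP)\ge 1/3,\qquad \|AP\|_F^2=\Ot(m).
\]
\end{thm}

Put $H=(AP)^*AP$. The consistent system $APy-f=0$ in the unknowns $(y,f)$ has sparse rows and $\kappa_s^2=\Ot(m)$. Its solution nearest to a point $(c,0)$ has $y=(I+H)^{-1}c$, and $I+H$ is within a constant factor of $H$. So, in these coordinates, randomized Kaczmarz with iterative refinement solves the normal equations in nearly linear time.

\subsubsection{Removing the randomness}

The second part reaches the same bound without random choices. The usual way to precondition $I+H$ is by a small sample of the rows. We do not know how to certify such a sample in nearly linear deterministic time, and we do not try. Our preconditioners consist of a few rows with large weight, called \emph{witnesses}, together with \emph{all} other rows at a small weight. They are therefore always valid. A poor choice of witnesses only makes them expensive to apply, because many rows of small weight then have residuals too large to neglect.

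A data structure lists these rows. Whenever the list is long, it either improves its description of the rows or gains many new witnesses. Reflections show that the second outcome is rare. Each new witness adds half a bit to the entropy of a random product of reflections. For balanced rows such a product is a permutation matrix with phases, so its entropy is small.

\subsection{Comparison with previous algorithms}

Table~\ref{tab} lists the closest published bounds that we know. Real balanced matrices correspond to symmetric diagonally dominant systems, which include Laplacian systems.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|l|l|l|l|}
\hline
Algorithm & Two-variable systems covered & \# operations & Type\\ \hline
Conjugate gradients & all & $O(mn)$ & Deterministic\\
Reflections \cite{Shao} & real, consistent & $O(m\eta(A)\log(1/\eps))$ & Deterministic\\
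\cite{ST,KMP,KOSZ} & real, balanced & $\Ot(m\log(1/\eps))$ & Randomized\\
\cite{KLPSS} & complex, balanced & $\Ot(m\log(1/\eps))$ & Randomized\\
\cite{DS} & real, $\alpha_e\beta_e\le0$ & $\Ot(m\log(\kappa(A)/\eps))$ & Randomized\\
\cite{CGLNPS} & real, balanced & $m^{1+o(1)}\log(1/\eps)$ & Deterministic\\
Theorem~\ref{thm:main} & all & $\Ot(m\log(1/\eps))$ & Deterministic\\ \hline
\end{tabular}
\caption{Algorithms for two-variable systems.}\label{tab}
\end{table}

\begin{enumerate}
\item For general two-variable matrices we know of no earlier nearly linear bound that is free of the condition number, even with randomization. Such a matrix can have $\log\kappa(A)=\Omega(n)$ with entries in $\{0,1,-2\}$. For complex matrices, even balanced ones, we know of no published deterministic bound close to linear.
\item Our algorithm is a multilevel row-action method. It is not an ordering rule for the plain iteration (\ref{eq:kac}). The power of $\log m$ is large and we do not analyze rounding errors, so we make no claim about practical performance.
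\end{enumerate}

\subsection{Related work}

The published deterministic solvers for undirected and directed Laplacians \cite{CGLNPS,KMPG} rest on certified expander decompositions, which cost a factor $m^{o(1)}$. See \cite{LV} for recent work on deterministic sparsification. Data structures that find large residuals with the help of expander decompositions appear in \cite{BLN} for graphs and in \cite{JKLS} for real two-variable matrices. They are randomized.

Several of our tools are adapted from earlier work.
\begin{itemize}
\item Recursive preconditioning, with one tree kept at all levels, comes from \cite{ST,KMP}. The sparse representation of tree paths follows \cite{KOSZ}. Inexact second-order iterations were analyzed in \cite{GO}.
\item The entropy argument in Lemma~\ref{lem:refl} is modelled on the cut-matching game of \cite{KKOV}, and it resembles lower bounds for two-query locally decodable codes \cite{GKST}. The inequality for products of projections in its proof is a form of the quantum union bound \cite{Gao}.
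\item We use ball growing \cite{Awe} and the logarithmic method \cite{BS}.
\item Making an $M$-matrix diagonally dominant by a diagonal scaling, found through a sequence of easier systems, is the approach of \cite{DS,AJSS}. Our sequence has length $O(\log m)$ regardless of the condition number.
\end{itemize}

\subsection{Outline of this paper}

Section~\ref{sec:pre} collects general lemmas. Section~\ref{sec:find} constructs the data structure. Section~\ref{sec:full} treats matrices with full column rank, in three cases of increasing generality. Section~\ref{sec:gen} completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:pre}

An operation is an addition, subtraction, multiplication, division, square root or comparison of real numbers, or an operation on $O(\log m)$-bit integers. We put $\ell=\lceil\log_2m\rceil$. Since $m$ serves only as an upper bound, we may assume that it exceeds any fixed constant.

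For a positive semidefinite matrix $Q$ we write $Q(y)=\|y\|_Q^2=y^*Qy$. An \emph{$\eps$-solver} for $Q\succ0$ is a procedure that, given $b$, returns $y$ with $\|y-Q^{-1}b\|_Q\le\eps\|Q^{-1}b\|_Q$. It need not be linear. For a graph $G$ with positive edge lengths we put $G(x)=\sum_{uv}|x_u-x_v|^2/\len(uv)$.

\begin{lem}[Low-stretch trees \cite{EEST,AN}]\label{lem:lsst}
Given a connected multigraph with $m$ edges of positive lengths, one can compute deterministically, in $\Ot(m)$ operations, a spanning tree $T$ with $\sum_{uv}\dist_T(u,v)/\len(uv)=\Ot(m)$. The sum is over all edges.
\end{lem}

We also use standard tree routines, each of polylogarithmic cost per query after nearly linear preprocessing. They give distances, lowest common ancestors, sums along paths, the first marked vertex on a path, and the nearest marked vertex.

\begin{lem}\label{lem:haar}
Let $T$ be a tree with root $o$ and $n\le m$ edges. In $\Ot(n)$ operations one can compute row vectors $p_v\in\mathbb R^n$, each with $O(\ell^2)$ nonzero entries, with the following property. In some orthonormal basis indexed by the edges of $T$, the vector $p_v$ has entry $\sqrt{\len(t)}$ at each edge $t$ of the path from $o$ to $v$, and is zero elsewhere.
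\end{lem}

\begin{proof}
Decompose $T$ into heavy paths. A path from $o$ meets $O(\ell)$ of them, each in an initial segment. On one heavy path put $\omega=(\sqrt{\len(t)})_t$, and bisect its edges recursively. For each bisection $I=I_1\cup I_2$, take a unit vector in the span of $\omega|_{I_1}$ and $\omega|_{I_2}$ that is orthogonal to $\omega|_I$. Together with $\omega/\|\omega\|$ these vectors form an orthonormal basis. The restriction of $\omega$ to an initial segment is orthogonal to the vector of $I$ unless the segment ends inside $I$. So it has $O(\ell)$ nonzero coefficients, and they can be computed from prefix sums.
\end{proof}

Thus $p_o=0$ and $\|p_u-p_v\|^2=\dist_T(u,v)$. The substitution $x_v=p_vy$ is invertible on the vectors with $x_o=0$, and it gives $T(x)=\|y\|^2$.

Throughout the paper we fix the constants
\[
K=5\cdot10^5,\qquad \chi=2K,\qquad \eps_0=\chi^{-2}.
\]

\begin{lem}\label{lem:iter}
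Let $Q,Q'\succ0$, and let $\Prec$ be an $\eps_0$-solver for $Q'$.
\begin{enumerate}
\item[(a)] If $Q'/8\preceq Q\preceq8Q'$, then $O(\log(1/\eps))$ calls to $\Prec$ and products with $Q$ give an $\eps$-solver for $Q$.
\item[(b)] Suppose that $Q/\chi\preceq Q'\preceq2Q$, and that a procedure $\Mult$ satisfies $\|\Mult(y)-Qy\|_{Q^{-1}}\le\eps_0^2\|y\|_Q$. Put $\varrho=1-(2\chi)^{-1/2}$ and $y_{-1}=y_0=0$. Then $K$ steps of
\begin{equation}\label{eq:iter}
y_{t+1}=y_t+\chi^{-1}\Prec\big(b-\Mult(y_t)\big)+\varrho^2(y_t-y_{t-1})
\end{equation}
give an $\eps_0$-solver for $Q$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The step $y\leftarrow y+\frac18\Prec(b-Qy)$ multiplies the $Q$-norm of the error by at most $1-1/64+\eps_0$.

(b) All norms are $Q$-norms. Assume $\|Q^{-1}b\|=1$ and put $e_t=y_t-Q^{-1}b$. The operator $X=\chi^{-1}Q'^{-1}Q$ is self-adjoint for the $Q$-inner product, with spectrum in $[1/(2\chi),1]$. The assumptions give
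\[
e_{t+1}=(1+\varrho^2-X)e_t-\varrho^2e_{t-1}+\xi_t,\qquad \|\xi_t\|\le2\eps_0\|e_t\|+2\eps_0^2 .
\]
The operator $Y=(1+\varrho^2-X)/(2\varrho)$ has spectrum in $[0,1]$. Let $\Phi_t=\varrho^tU_t(Y)$, where $U_t$ is the Chebyshev polynomial of the second kind. Then $\|\Phi_t\|\le(t+1)\varrho^t$ and
\[
e_t=(\Phi_t-\varrho^2\Phi_{t-1})e_0+\sum_{s<t}\Phi_{t-1-s}\xi_s .
\]
Put $\omega=1-(8\chi)^{-1/2}$. We have $\varrho\le\omega^2$ and $(t+1)\omega^t\le\sqrt{8\chi}$. Also $\sum_t(t+1)\omega^t=8\chi$ and $\sum_t(t+1)\varrho^t=2\chi$. We claim that $\|e_t\|\le12\sqrt\chi\,\omega^t+8\chi\eps_0^2$. If this holds for all earlier indices, then
\[
\|e_t\|\le6\sqrt\chi\,\omega^t+192\eps_0\chi^{3/2}\omega^{t-1}+2\chi(16\chi\eps_0^3+2\eps_0^2),
\]
which implies the claim. Since $\omega^K\le e^{-176}$, we get $\|e_K\|\le\eps_0$.
\end{proof}

The next lemma is where reflections enter. Consider equations $h_i=\gamma h_j$ on $\C^N$, with $i\ne j$ and $|\gamma|=1$. For such an equation $e$, put $\res_e(h)=h_i-\gamma h_j$. The reflection $\R_e$ in its hyperplane maps $(h_i,h_j)$ to $(\gamma h_j,\bar\gamma h_i)$ and fixes the other coordinates. A \emph{matching} is a set of such equations with no coordinate in common.

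\begin{lem}[Counting reflections]\label{lem:refl}
Let $F_1,\dots,F_k$ be matchings. Suppose that for each $t$ there are $h\in\C^N$ and $\delta>0$ such that
\[
|\res_e(h)|\ge\delta\quad(e\in F_t),\qquad
\sum_{s<t}\sum_{e\in F_s}|\res_e(h)|^2\le\frac{|F_t|\delta^2}{40}.
\]
Multiply all the reflections in order, with those of $F_1$ acting first. Let $\mathcal N$ be the number of distinct matrices obtained by omitting some factors of this product. Then $\sum_t|F_t|\le2\log_2\mathcal N$.
\end{lem}

\begin{proof}
Take independent uniform bits $\xi_e$. Put $\Pi_0=I$ and $\Pi_t=\big(\prod_{e\in F_t}\R_e^{\xi_e}\big)\Pi_{t-1}$. Fix $t$ and the corresponding $h$ and $\delta$.

The mean of $\R_e^{\xi_e}$ is the Kaczmarz projection $(I+\R_e)/2$. Let $\mathcal P_1,\dots,\mathcal P_q$ be these projections for the equations of $F_1,\dots,F_{t-1}$. Put $h^{(i)}=\mathcal P_i\cdots\mathcal P_1h$, so that $\E\,\Pi_{t-1}h=h^{(q)}$. Let
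\[
S=\sum_i\|(I-\mathcal P_i)h\|^2\le|F_t|\delta^2/80,\qquad \Delta=\re\langle h,h-h^{(q)}\rangle .
\]
Since $h-h^{(q)}=\sum_i(I-\mathcal P_i)h^{(i-1)}$, the Cauchy--Schwarz inequality gives
\[
\Delta^2\le S\sum_i\|(I-\mathcal P_i)h^{(i-1)}\|^2=S\big(\|h\|^2-\|h^{(q)}\|^2\big)\le2S\Delta .
\]
Hence $\E\|\Pi_{t-1}h-h\|^2=2\Delta\le4S\le|F_t|\delta^2/20$.

We now guess the bits of $F_t$ from $\Pi_t$. For $e\in F_t$, look at the two coordinates of $e$ and decide whether $\Pi_th$ is closer there to $h$ or to $\R_eh$. These two candidates are at distance at least $\sqrt2\,\delta$. So the guess is correct unless $\Pi_{t-1}h-h$ has squared norm at least $\delta^2/2$ on those coordinates. The expected number of wrong guesses is therefore at most $|F_t|/10$.

The binary entropy of $1/10$ is less than $1/2$. By Fano's inequality and concavity, the bits $\xi$ of $F_t$ satisfy $\mathrm H(\xi\mid\Pi_t)\le|F_t|/2$. The pairs $(\Pi_t,\xi)$ and $(\Pi_{t-1},\xi)$ determine each other, so $\mathrm H(\Pi_t)\ge\mathrm H(\Pi_{t-1})+|F_t|/2$. Finally $\mathrm H(\Pi_k)\le\log_2\mathcal N$.
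\end{proof}

Our last lemma shows that Gaussian elimination gives a preconditioner of polynomial quality.

\begin{lem}\label{lem:elim}
Let $A$ be an $m\times n$ two-variable matrix. In $\Ot(m)$ operations one can order the variables, declare some of them free, and compute a matrix $U$ with the following properties.
\begin{enumerate}
\item[(a)] For each variable $v$ that is not free, $U$ has one row. It has the form $px_v$ or $px_v+qx_{v'}$, where $p\ne0$ and $v'$ comes after $v$.
\item[(b)] $\|Ax\|\le\sqrt{mn}\,\|Ux\|$ and $\|Ux\|\le16m^2\sqrt n\,\|Ax\|$ for all $x$.
\item[(c)] If $A$ is real and each row with two nonzero entries has entries of opposite signs, then the same holds for $U$.
\end{enumerate}
\end{lem}

\begin{proof}
Call the nonzero entries of a row of $A$ its \emph{ends}. Each variable starts with the list of ends in its column. Repeatedly take a remaining variable $v$ with a shortest list. If all remaining rows vanish at $v$, declare $v$ free and discard its list. Otherwise choose a remaining row whose entry at $v$ has the largest modulus. Move this pivot row to $U$, and subtract multiples of it from the other rows to clear column $v$. If the pivot has a second nonzero entry, at $v'$, append the list of $v$ to that of $v'$. If not, discard the list.

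A row can be nonzero only at variables whose lists contain its ends. If its ends lie in two different lists that have not been discarded, then both entries are nonzero. An end is moved only when the length of its list at least doubles, which gives the running time. Properties (a) and (c) are immediate. All multipliers have modulus at most one, and this gives the first inequality in (b).

For the second, let $\|Ax\|\le1$. When $v$ is eliminated, charge the modulus of the value of the pivot row at $x$ to every end in the list of $v$. The value of a current row is then at most one plus the charges of its ends.

In a list of length $s$ every charge is at most $s^2$. Indeed, merging lists of lengths $s\le t$ produces charges at most $s^2+(1+s^2+t^2)\le(s+t)^2$. When a list of length $s$ is discarded, the ends of the pivot lie in this list or in one discarded earlier. So the largest charge in the discarded lists grows by at most $1+3s^2\le4s^2$. There are at most $2m$ ends. Hence all charges, and therefore all entries of $Ux$, are at most $16m^2$ in modulus.
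\end{proof}

\section{Finding the rows with large residuals}\label{sec:find}

In this section we fix a rooted tree $T$ with at most $m$ edges, and the vectors $p_v$ of Lemma~\ref{lem:haar}.

\begin{defn}[Tree row]
A tree row is a vector $a_e=\sqrt{w_e}\,(p_u-\gamma_ep_v)$, with $w_e>0$ and $|\gamma_e|=1$, such that
\begin{equation}\label{eq:treerow}
w_e\dist_T(u,v)\le1,\qquad w_e|1-\gamma_e|^2\dist_T(o,v)\le1 .
\end{equation}
\end{defn}

A tree row has norm at most $2$. A set $H$ of rows is identified with the matrix $\sum_{e\in H}a_e^*a_e$. Thus $H(y)=\sum_{e\in H}|a_ey|^2$.

\begin{thm}[Row finder]\label{thm:find}
There is an absolute constant $c$ with the following property. Let $d\ge1$ and $1\le\Lambda\le\ell^{O(1)}$. A deterministic data structure can maintain a growing set $H$ of at most $m$ tree rows, and a growing set $W\subseteq H$ of witnesses with $|W|\le|H|/\Lambda$, under two operations.
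\begin{itemize}
\item $\Update$ adds a given set of rows to $H$ and may enlarge $W$.
\item $\List(y,B)$ requires $B\ge W(y)+d\|y\|^2$. It changes neither $H$ nor $W$, and returns $L\subseteq H$ with
\[
(H\setminus L)(y)\le\Lambda\ell^cB .
\]
\end{itemize}
Suppose that there are $k'$ operations in all, and never more than $k\ge1$ calls to $\List$ in succession. Count reading a coordinate of $y$ as one step. Then the total time, including that for writing the lists, is
\[
\Ot\big(k'(1+|H|/d)+k|H|\big),
\]
where $|H|$ is the final size.
\end{thm}

The rest of the section proves this theorem. For a large absolute constant $C$, put
\[
\phi=\frac1{C\ell^2},\qquad R=\lceil4\ell/\phi\rceil,\qquad D=\lceil C\Lambda\ell^2\rceil,\qquad \beta=\frac{640(10^4R)^2}{\phi}.
\]
Fix a net of $q=O(R)$ points on the unit circle that contains $1$ and comes within $1/(100R)$ of every point of the circle. If $d<4qD$, then $\List$ can simply return $H$. So assume $d\ge4qD$.

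The rows are kept in $O(\ell)$ \emph{buckets}. We first describe one bucket, built from a set $E$ of rows. During its life it turns some rows into witnesses and \emph{evicts} others. Evicted rows are inserted again in Section~\ref{sec:insert}.

\subsection{Building a bucket}

For any multiset of $s$ vertices of $T$, there are at most $s/d$ \emph{terminals} whose removal leaves at most $d$ of these vertices in each component. To find them, go up from the leaves and take a vertex whenever more than $d$ uncovered vertices lie in its subtree. It is enough to visit the given vertices and their lowest common ancestors, so this costs $\Ot(s)$.

Sort $E$ by weight and cut it greedily into classes, so that the class with smallest weight $w$ consists of the weights in $[w,2w)$. For each class choose terminals for the endpoints of its rows. Choose a further set of \emph{common} terminals for all endpoints of $E$, and add $o$ to it.

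We now shorten each row $e$, with endpoints $u,v$.
\begin{itemize}
\item If the path from $u$ to $v$ contains at least two terminals of the class of $e$, let $\hat u$ and $\hat v$ be the first and the last. Call $e$ a \emph{link} and put $\hat a_e=\sqrt{w_e}(p_{\hat u}-\gamma_ep_{\hat v})$.
\item Otherwise let $\hat v$ be the first common terminal on the path from $v$ to $o$. Call $e$ a \emph{loop} and put $\hat a_e=\sqrt{w_e}(1-\gamma_e)p_{\hat v}$.
\end{itemize}

\begin{lem}\label{lem:short}
$\sum_{e\in E}|(a_e-\hat a_e)y|^2=O(d\ell)\|y\|^2$ for all $y$.
\end{lem}

\begin{proof}
We work in the edge basis of Lemma~\ref{lem:haar}. Up to unit factors, $a_e-\hat a_e$ is a sum of at most two pieces of $\sqrt{w_e}(p_u-p_v)$ and, for a loop, the piece $\sqrt{w_e}(1-\gamma_e)(p_v-p_{\hat v})$. Every piece has norm at most one by (\ref{eq:treerow}). It starts at an endpoint of $e$ and does not pass through a terminal of the relevant set. So it is supported on the edges that touch one component, and a component supports at most $d$ pieces. Hence the pieces belonging to one terminal set contribute at most $d\|y\|^2$.

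This settles the common terminals. It remains to sum over the classes. In the class of $w$, separate the tree edges $t$ with $w\len(t)\le m^{-2}$. On them each piece has squared norm at most $2/m$, so all classes together contribute $O(\|y\|^2)$. The other edges of a piece satisfy $m^{-2}<w\len(t)\le1$. A given edge satisfies this for $O(\ell)$ classes, which proves the bound.
\end{proof}

Consequently, in a call $\List(y,B)$, a suitable $B'=O(\ell B)$ satisfies
\begin{equation}\label{eq:Bprime}
\sum_{e\in E\cap W}|\hat a_ey|^2\le B',\qquad \|y\|^2\le B' .
\end{equation}

Loops with the same $\hat v$ have parallel vectors $\hat a_e$. Sort them by decreasing norm, and make those in positions $D,2D,\dots$ witnesses. Those in positions below $D$ are included in every list. By (\ref{eq:Bprime}), the remaining loops have $\sum|\hat a_ey|^2\le DB'$.

The links form a graph as follows. Let $e$ be a link in the class of $w$, and let $\zeta$ be a point of the net nearest to $\gamma_e$. Then $e$ joins the \emph{nodes} $(\hat u,w,\zeta,\mathrm{left})$ and $(\hat v,w,\zeta,\mathrm{right})$. A vector $y$ gives these nodes the \emph{heights} $\sqrt w\,p_{\hat u}y$ and $\zeta\sqrt w\,p_{\hat v}y$. From now on $u,v$ denote nodes and $h_u,h_v$ their heights. With $\gamma'_e=\gamma_e/\zeta$, the residual $\res_e=h_u-\gamma_e'h_v$ satisfies
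\[
\tfrac12|\hat a_ey|^2\le|\res_e|^2\le|\hat a_ey|^2 .
\]

For a connected component of this graph, let $\Upsilon$ be the largest value of $\sqrt w\,\|p_z\|$ over the terminals $z$ of its nodes. Each of these terminals is within tree distance $2m/w$ of the endpoints of every link in the component. So (\ref{eq:treerow}) gives, within the component,
\begin{equation}\label{eq:ups}
|h_v|\le\Upsilon\|y\|,\qquad |1-\gamma_e'|\le|1-\gamma_e|\le4\sqrt m/\Upsilon .
\end{equation}

Divide the links at each node $v$ into $\mu(v)=\lceil\deg(v)/D\rceil$ groups of size at most $D$, called \emph{slots}. Thus a link joins two slots. We regard $\mu$ as a fixed measure on the nodes. There are at most $4q|E|/d\le|E|/D$ nodes, so the number $N$ of slots satisfies
\begin{equation}\label{eq:N}
N\le3|E|/D .
\end{equation}

A link is \emph{live} until it is evicted or becomes a witness. We maintain a partition of the nodes into \emph{clusters}, a unit complex number $g_v$ for each node, and a \emph{tolerance} $\theta\le1/(100R)$ for each cluster. The invariant is that every live link lies within one cluster and satisfies
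\begin{equation}\label{eq:inv}
|g_u-\gamma_e'g_v|\le\theta .
\end{equation}
Initially the clusters are the connected components, $g=1$, and $\theta=\max_e|1-\gamma'_e|$ in each component.

\subsection{Listing}

Given $y$, compute the heights and put $f_v=h_v/g_v$. The \emph{center} $\bar f$ of a cluster is the complex number whose real and imaginary parts are $\mu$-medians of $\re f$ and $\im f$ on that cluster. By (\ref{eq:inv}), every live link satisfies
\begin{align}
|\res_e|&\le|f_u-\bar f|+|f_v-\bar f|+\theta|\bar f|,\label{eq:up}\\
|f_u-f_v|&\le|\res_e|+\theta\min(|f_u|,|f_v|).\label{eq:down}
\end{align}
Define
\[
z_v=\max\big\{|\re(f_v-\bar f)|,\ |\im(f_v-\bar f)|,\ 100R\,\theta|\bar f|\big\},\qquad \nu(t)=\mu\{v:z_v\ge t\},
\]
where $\nu$ counts the nodes of all clusters of the bucket. If $z_v^2\,\nu(z_v)\le\beta B'$ for all $v$, put $Z=\emptyset$. Otherwise let $\tau$ be the smallest value $z_v$ for which this fails, and put $Z=\{v:z_v>\tau/2\}$. The bucket lists the live links that touch $Z$. This takes time $\Ot(1+|E|/d+\mu(Z))$.

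If $Z\neq\emptyset$, then
\begin{equation}\label{eq:Z}
\tau^2\nu(\tau)>\beta B',\qquad \nu(\tau)\le\mu(Z)\le4\nu(\tau).
\end{equation}
For the last inequality, let $\tau'$ be the smallest value of $z$ on $Z$. Then either $\tau'=\tau$ or $\tau'^2\nu(\tau')\le\beta B'$.

By (\ref{eq:up}) we have $|\res_e|\le3(z_u+z_v)$. So the live links that are not listed satisfy
\begin{equation}\label{eq:unlisted}
\sum_e|\res_e|^2\le18D\sum_{v\notin Z}\mu(v)z_v^2\le18D\beta B'\sum_v\frac{\mu(v)}{\nu(z_v)}=O(D\beta\ell B').
\end{equation}

\subsection{Learning}

The bucket remembers the call to $\List$ with the largest $\mu(Z)$ since the last $\Update$. If this $Z$ is nonempty, the next $\Update$ runs Algorithm~\ref{alg:learn} on the data of that call.

\begin{algorithm}[H]
\caption{Learning from a long list}\label{alg:learn}
\begin{algorithmic}[1]
\State Put $\delta=\tau/(10^4R)$. Call a live link \emph{long} if it touches $Z$ and $|\res_e|\ge\delta$. Find a maximal set $F$ of long links, no two of which share a slot.
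\State If $|F|\ge\phi\mu(Z)$, make the links of $F$ witnesses and stop.
\State Evict all long links.
\State Call a cluster \emph{loose} if $100R\theta|\bar f|>\tau/2$, and \emph{tight} otherwise. The \emph{seeds} are the nodes with $z_v\ge\tau$ in tight clusters, and the nodes with $|h_v|\ge|\bar f|/\sqrt2$ in loose clusters.
\State While some seed is still in its old cluster, let $S_i$ be the set of nodes within $i$ live links of it. Take the least $i$ with $\mu(S_{i+1})\le(1+\phi)\mu(S_i)$. Evict the live links that leave $S_i$, and make $S_i$ a new cluster. If the old cluster is tight, keep $g$ and $\theta$ on $S_i$. If it is loose, put $g_v=h_v/|h_v|$ on $S_i$ and give $S_i$ the tolerance $\theta/2$.
\end{algorithmic}
\end{algorithm}

\begin{lem}\label{lem:witness}
During the life of a bucket, Step 2 creates $O(N\ell)$ witnesses.
\end{lem}

\begin{proof}
We apply Lemma~\ref{lem:refl} with the slots as coordinates. A slot gets the height of its node. Each set $F$ accepted in Step 2 is a matching, and (\ref{eq:Z}) gives $|F|\delta^2\ge640B'$. In particular $\delta^2\ge640\|y\|^2/m$.

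For the analysis only,`round the argument of each $\gamma'_e$ to the nearest multiple of $1/(\Upsilon\sqrt m)$, where $\Upsilon$ belongs to the component of $e$. By (\ref{eq:ups}), this changes each residual by at most $\|y\|/(2\sqrt m)\le\delta/2$. So the rounded residuals are at least $\delta/2$ on $F$. By (\ref{eq:Bprime}), their squares on the earlier witnesses sum to at most $4B'\le|F|(\delta/2)^2/40$. Thus Lemma~\ref{lem:refl} applies.

By (\ref{eq:ups}), each rounded argument is at most $8m$ rounding units in absolute value. A product of at most $m$ of the reflections therefore permutes the slots within components, and multiplies each slot by one of at most $16m^2+1$ phases. Hence $\mathcal N\le N!\,(16m^2+1)^N$.
\end{proof}

\begin{lem}\label{lem:carve}
Step 5 preserves the invariant (\ref{eq:inv}). The clusters it creates lie in $Z$ and have total measure at least $\mu(Z)/8$. During the life of a bucket, each node is placed in a new cluster $O(\ell)$ times.
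\end{lem}

\begin{proof}
Since $(1+\phi)^R>N$, every new cluster is a ball of radius at most $R$. After Step 3, each live link that touches $Z$ has $|\res_e|<\delta$.

Let $v_0$ be a seed in a tight cluster, and put $z_0=z_{v_0}\ge\tau$. Then $\theta|\bar f|\le z_0/(200R)$, and the real or imaginary part of $f_{v_0}-\bar f$ has modulus $z_0$. Suppose that $|f_u-f_{v_0}|\le z_0/10$. Then $u\in Z$. By (\ref{eq:down}), every live link $uv$ satisfies
\[
|f_u-f_v|\le\delta+\theta(|\bar f|+2z_0)\le z_0/(10R).
\]
By induction on the distance from $v_0$, the whole ball has $|f_v-f_{v_0}|\le z_0/10$. So it lies in $Z$, and strictly on one side of a median. Its measure is therefore at most half that of the old cluster at the time of the call.

A loose cluster lies entirely in $Z$, and it has $\delta\le\theta|\bar f|/50$. The modulus of $h$ changes by less than $\delta$ along a live link, so $|h_v|\ge|\bar f|/2$ on the ball. For a live link in the ball, the new values of $g$ satisfy
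\[
|g_u-\gamma'_eg_v|\le2|\res_e|/|h_u|\le4\delta/|\bar f|\le\theta/2 .
\]
So the invariant is preserved.

By the definition of the center, the seeds of a loose cluster carry at least half of its measure. Hence all seeds together have measure at least $\nu(\tau)/2\ge\mu(Z)/8$. Each seed ends up in a new cluster.

The measure of the cluster of a node can be halved only $O(\ell)$ times. The same is true of its tolerance. Indeed, $\theta\Upsilon\le4\sqrt m$ at the start, by (\ref{eq:ups}). On the other hand, $\tau^2\ge\|y\|^2/(2m)$ and $|\bar f|\le\sqrt2\,\Upsilon\|y\|$, so a loose cluster has $\theta\Upsilon\ge1/(400R\sqrt m)$.
\end{proof}

Step 3 evicts at most $2D|F|\le2D\phi\mu(Z)$ links, because $F$ is maximal. Step 5 evicts at most $D\phi\mu(S_i)$ links for each ball $S_i$. So Lemmas~\ref{lem:witness} and \ref{lem:carve}, together with (\ref{eq:N}), give the following totals over the life of the bucket:
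\begin{equation}\label{eq:totals}
\#\,\text{witnesses}=O(\ell|E|/D),\qquad
\#\,\text{evictions}=O(\phi\ell|E|),\qquad
\sum D\mu(Z)=O(\ell|E|/\phi).
\end{equation}
The sum is over the runs of Algorithm~\ref{alg:learn}, each of which takes time $\Ot(D\mu(Z))$. Each run uses the largest of at most $k$ calls to $\List$. The calls after the last run list at most $k|E|$ links. Hence the bucket lists $\Ot(k|E|)$ links in all.

\subsection{Inserting rows}\label{sec:insert}

An $\Update$ first lets every bucket learn. It then inserts the new rows and the evicted rows one at a time, as in a binary counter. There is at most one bucket of each rank, and an inserted row forms a bucket of rank $0$. Two buckets of equal rank are replaced by a freshly built bucket of the next rank, which omits their witnesses and evicted rows.

After $I\le2m$ insertions there are at most $\ell+2$ ranks. So the buckets built so far have total size $O(\ell I)$. By (\ref{eq:totals}) they cause $O(\phi\ell^2I)\le I/4$ evictions if $C$ is large. It follows by induction that $I\le2|H|$ at all times. Then (\ref{eq:totals}) gives $|W|=O(\ell^2|H|/D)\le|H|/\Lambda$. The time bound follows by summing over the buckets.

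Every row of $H$ is a witness or belongs to a current bucket. The witnesses contribute at most $B$ to $(H\setminus L)(y)$. By Lemma~\ref{lem:short}, the bound for loops and (\ref{eq:unlisted}), each of the $O(\ell)$ buckets contributes $O(D\beta\ell^2B)$. The total is at most $\Lambda\ell^cB$ for an absolute constant $c$. This proves Theorem~\ref{thm:find}.\qed

\section{Systems with full column rank}\label{sec:full}

\subsection{Case 1: the identity plus tree rows}

\begin{thm}\label{thm:tree}
Let $H_0$ be a set of at most $m$ tree rows. There is a deterministic $\eps_0$-solver for $I+H_0$ that uses $\Ot(m)$ operations.
\end{thm}

Put $\eps_1=\eps_0^4/8$. Let $J$ and $r$ be the least positive integers with
\[
8mK^{-J}\le\eps_0,\qquad 2^r\ge J\ell^c/\eps_1 .
\]
Put $\Lambda=JK^r$ and $\Gamma=\Lambda\ell^c$. Then $K^J=O(m)$ and $\Lambda=\ell^{O(1)}$. Since $\chi=2K$, we also have $\Gamma\le\eps_1\chi^r$.

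The algorithm maintains growing sets $H_0\supseteq H_1\supseteq H_2\supseteq\cdots$. All but $H_0$ start empty. For each pair $(j,a)$ with $a\ge0$ and $r(a+1)\le j<J$, there is a row finder $\mathcal D_{j,a}$ with parameters $\Lambda$ and $d=K^{j-r(a+1)}$. It receives the rows of $H_a$, and its witnesses are added to $H_{a+1}$. By Theorem~\ref{thm:find}, at all times
\begin{equation}\label{eq:sizes}
|H_a|\le mK^{-ra}.
\end{equation}
The solver is $\Solve_0$ in Algorithm~\ref{alg:solve}. The procedures $\Mult_i$ are defined below.

\begin{algorithm}[H]
\caption{The recursive procedure $\Solve_i(b)$}\label{alg:solve}
\begin{algorithmic}[1]
\State If $i=J$, return $b$.
\State Update every $\mathcal D_{j,a}$ with $j-r(a+1)=i$, giving it the rows of $H_a$ that it does not yet hold. Add its new witnesses to $H_{a+1}$. Let $t_i$ be the time at which this step ends.
\State Run $K$ steps of (\ref{eq:iter}) with $\Mult=\Mult_i$ and $\Prec=\Solve_{i+1}$. Return $y_K$.
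\end{algorithmic}
\end{algorithm}

The time $t_i$ always refers to the active call at level $i$, and $t_J$ is the start of the call at level $J$. Thus $t_0\le t_1\le\cdots$. Write $H_a[t]$ for the set $H_a$ at time $t$, and put $G_s=H_{\lceil s/r\rceil}$. The matrix of a call at level $j$ is
\begin{equation}\label{eq:Q}
Q_j=I+\sum_{s=0}^j\chi^{s-j}\,G_s[t_{j-s}] .
\end{equation}
In particular $Q_0=I+H_0$. The delays in (\ref{eq:Q}) make a new witness gain weight gradually, as the enclosing calls finish. As a result, no matrix changes while it is in use.

\begin{lem}\label{lem:chain}
During a call at level $j<J$, the matrix $Q_j$ is constant. All $K$ recursive calls have the same matrix $Q_{j+1}$, and $Q_j/\chi\preceq Q_{j+1}\preceq2Q_j$.
\end{lem}

\begin{proof}
Since $G_0=H_0$ never changes,
\[
Q_{j+1}=I+\chi^{-j-1}H_0+\sum_{s=0}^j\chi^{s-j}G_{s+1}[t_{j-s}] .
\]
So both matrices depend only on $t_0,\dots,t_j$. The upper bound follows from $G_{s+1}[t]\subseteq G_s[t]$. For the lower bound, compare the terms of index $s$ in (\ref{eq:Q}) and use $G_s[t_{j+1-s}]\supseteq G_s[t_{j-s}]$.
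\end{proof}

We now define $\Mult_j(y)$. Put $\bar a=\lfloor j/r\rfloor$. For $a\ge\bar a$, put $L_a=H_a$ and $\mathcal E_a=0$. For $a=\bar a-1,\dots,0$ in turn, write $i=j-r(a+1)$ and compute
\[
B_a=\big(H_{a+1}[t_i]\cap L_{a+1}\big)(y)+\mathcal E_{a+1}+K^i\|y\|^2,\qquad \mathcal E_a=\Gamma B_a .
\]
Let $L_a$ consist of the rows that $\mathcal D_{j,a}$ returns for $\List(y,B_a)$, together with the \emph{pending} rows. These are the rows of $H_a$ that $\mathcal D_{j,a}$ does not yet hold. Finally, return
\[
\Mult_j(y)=y+\sum_{s=0}^j\chi^{s-j}\sum_{e\in G_s[t_{j-s}]\cap L_{\lceil s/r\rceil}}a_e^*a_ey .
\]

\begin{lem}\label{lem:mult}
$\|\Mult_j(y)-Q_jy\|_{Q_j^{-1}}\le\eps_0^2\|y\|_{Q_j}$.
\end{lem}

\begin{proof}
We show by downward induction that $(H_a\setminus L_a)(y)\le\mathcal E_a$. The finder $\mathcal D_{j,a}$ has not been updated since time $t_i$, so its witnesses lie in $H_{a+1}[t_i]$. The claim for $a+1$ then shows that $B_a$ is a valid argument for $\List$. Theorem~\ref{thm:find} gives the claim for $a$.

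Put $S=\sum_a\chi^{ra-j}\mathcal E_a$. Since $\Gamma\le\eps_1\chi^r$ and $\chi=2K$, we have for $a<\bar a$
\[
\chi^{ra-j}\mathcal E_a\le\eps_1\Big(\chi^{r(a+1)-j}H_{a+1}[t_i](y)+\chi^{r(a+1)-j}\mathcal E_{a+1}+2^{-i}\|y\|^2\Big).
\]
The first term in parentheses is the term $s=r(a+1)$ of $Q_j(y)$. Summing over $a$ gives $S\le\eps_1(2Q_j(y)+S)$, so $S\le4\eps_1Q_j(y)$.

Let $\Omega$ be the sum of the terms of $Q_j$ that $\Mult_j$ omitted. Then $0\preceq\Omega\preceq Q_j$ and $\Omega(y)\le2S$. Therefore
\[
\|\Omega y\|^2_{Q_j^{-1}}\le\Omega(y)\le8\eps_1Q_j(y)=\eps_0^4Q_j(y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
By (\ref{eq:sizes}) we have $|G_s|\le mK^{-s}$, so $\|Q_J-I\|\le8mK^{-J}\le\eps_0$. Hence $\Solve_J$ is an $\eps_0$-solver for $Q_J$. By Lemmas~\ref{lem:iter}(b), \ref{lem:chain} and \ref{lem:mult} and downward induction, $\Solve_j$ is an $\eps_0$-solver for $Q_j$ for every $j$.

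There are $K^{j+1}$ calls to $\Mult_j$. In each of them, the sets $H_a$ with $a\ge\bar a$ contain $O(K^{r-j}m)$ rows. So these rows cost $\Ot(m)$ in total.

Now fix $(j,a)$ with $a<\bar a$. Between two updates, $\mathcal D_{j,a}$ receives $k=K^{r(a+1)+1}$ calls. By (\ref{eq:sizes}),
\[
K^{j+1}\big(1+|H_a|/d\big)\le K^J+K^{r+1}m,\qquad k|H_a|\le K^{r+1}m .
\]
So this finder costs $\Ot(m)$ by Theorem~\ref{thm:find}. A row is pending for at most $k$ calls, so the pending rows cost $\Ot(m)$ as well. There are $O(\ell^2)$ pairs $(j,a)$. Membership in $H_a[t]$ is tested with time stamps.

It remains to account for the vector operations, since we cannot write out a full vector in each of the $O(m)$ calls. Within a call with right-hand side $b$, every vector has the form $\alpha b+\sigma$. Here $\sigma$ is supported on the coordinates of the rows listed during this call and its descendants. We store $\alpha$, a dictionary for $\sigma$, and the number $\|b\|^2$.

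The right-hand side of a recursive call is a vector of this form in its parent. So reading a coordinate takes at most $J+1$ dictionary searches. A norm, a linear combination, or the conversion of a result to the parent's form takes time $\Ot(1)$ per dictionary entry, plus $\Ot(1)$. Each listed row has $O(\ell^2)$ nonzero entries and is charged in at most $J+1$ nested calls. The total is $\Ot(m)$.
\end{proof}

\subsection{Case 2: $A$ is balanced}

\begin{prop}\label{prop:bal}
Let $A$ be balanced with full column rank, and put $M=A^*A$. In $\Ot(m)$ operations one can compute an invertible matrix $P$, with $O(\ell^2)$ nonzero entries per row, and a set $H_0$ of $\Ot(m)$ tree rows, such that $P^*MP=H_0\succeq I/5$.
\end{prop}

\begin{proof}
Up to unit factors, each row is $\sqrt{w_e}(x_u-\gamma_ex_v)$ with $|\gamma_e|=1$, or $\sqrt{w_e}\,x_v$. The rows of the first kind form a graph with edge lengths $1/w_e$. We may assume that it is connected, because the trees built below for different components can share their root. To \emph{split} a row is to replace it by $k$ copies of weight $w_e/k$. This does not change $M$.

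Let $T_0$ be the tree given by Lemma~\ref{lem:lsst}. Multiply the variables by unit complex numbers so that $\gamma_e=1$ on $T_0$. Then $T_0(x)\le M(x)$. Split the rows so that $w_e\dist_{T_0}(u,v)\le1$. There are now $\Ot(m)$ rows. Write each of them as
\[
\sqrt{w_e}\,(x_u-x_v)+\lambda_ex_v .
\]
Here $\lambda_e=\sqrt{w_e}(1-\gamma_e)$ for the first kind, while $u=v$ and $\lambda_e=\sqrt{w_e}$ for the second. Put $v_e=v$ and $\rho_e=|\lambda_e|^{-2}$. The path from $u$ to $v$ in $T_0$ has length at most $4\rho_e$.

Go through the rows with $\lambda_e\neq0$ in order of increasing $\rho_e$. Such rows exist, since $A$ has full column rank. Select $e$ unless some $e'$ selected earlier has $\dist_{T_0}(v_e,v_{e'})\le8\rho_e$. The paths of the selected rows are then disjoint. Form a graph $G$ from $T_0$ by adding a vertex $o$ and, for each selected $e$, an edge $v_eo$ of length $\rho_e$.

The quantity $|\lambda_ex_v|^2$ is at most twice the squared modulus of row $e$ at $x$, plus twice the part of $T_0(x)$ that comes from its path. Summing over the selected rows gives
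\[
G(x)\le T_0(x)+2M(x)+2T_0(x)\le5M(x)\qquad(x_o=0).
\]

Assign to each row its path from $u$ to $v$ in $T_0$, with weight $w_e$. If $\lambda_e\neq0$, assign to it also a path in $G$ from $v$ to $o$ of length at most $9\rho_e$, with weight $|\lambda_e|^2$. The selection rule provides such a path. Let the \emph{load} of an edge of $G$ be its length times the total weight of the paths through it. The loads sum to $\Ot(m)$.

Replace each edge of $G$ by $1+\lceil\text{load}\rceil$ parallel copies of the same length, and apply Lemma~\ref{lem:lsst} again. By the triangle inequality, the resulting spanning tree $T$ of $G$ satisfies
\[
\sum_e\big(w_e\dist_T(u,v)+|\lambda_e|^2\dist_T(o,v)\big)=\Ot(m).
\]
Split the rows once more so that each summand is at most one, and substitute $x_v=p_vy$. Every row becomes a tree row; a row of the second kind is read as $\sqrt{w_e}(p_v-p_o)$. Finally $\|y\|^2=T(x)\le G(x)\le5M(x)$.
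\end{proof}

Since $H_0\preceq I+H_0\preceq6H_0$, Theorem~\ref{thm:tree} and Lemma~\ref{lem:iter}(a) give the following.

\begin{cor}\label{cor:bal}
If $A$ is balanced with full column rank, then $A^*A$ has a deterministic $\eps$-solver that uses $\Ot(m\log(1/\eps))$ operations.
\end{cor}

\subsection{Case 3: $A$ is not balanced}

Products, quotients and moduli of vectors are taken entrywise. A \emph{balanced model} of $A$ consists of a positive vector $s$ and a balanced matrix $\tilde A$ with $O(m)$ rows such that
\[
\tfrac12\|Ax\|^2\le\|\tilde A(x/s)\|^2\le\tfrac32\|Ax\|^2\qquad\text{for all }x .
\]

Let $A^\circ$ be obtained from $A$ by replacing each row $\alpha x_u+\beta x_v$ with $|\alpha|x_u-|\beta|x_v$. Put $M^\circ=(A^\circ)^*A^\circ$. Note that $\|A^\circ|x|\|\le\|Ax\|$. For $s>0$ and $\xi=x/s$, expanding each row gives
\begin{equation}\label{eq:ident}
\|Ax\|^2=\sum_{e:\,\alpha\beta\ne0}|\alpha\beta|\,s_us_v\left|\frac{\alpha}{|\alpha|}\xi_u+\frac{\beta}{|\beta|}\xi_v\right|^2+\sum_v(M^\circ s)_v\,s_v\,|\xi_v|^2 .
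\end{equation}
So any $s>0$ with $M^\circ s\ge0$ yields a balanced model. Enforcing these entrywise inequalities through an approximate solver would need an accuracy that depends on the condition number. The next lemma shows that a weaker accuracy is enough.

\begin{lem}\label{lem:scale}
Suppose that $M^\circ\succ0$. Let $\sigma_v>0$ and $\Delta\ge1$ satisfy $\sigma_v^2/\Delta\le((M^\circ)^{-1})_{vv}\le\Delta\sigma_v^2$ for all $v$. Let $s_*$ solve $M^\circ s_*=1/\sigma$. Given a real vector $s$ with
\[
\|A^\circ(s-s_*)\|\le\frac1{24n\Delta^4},
\]
we obtain a balanced model of $A$ by replacing $(M^\circ s)_v$ with $1/\sigma_v$ in (\ref{eq:ident}). Moreover, $\|A^\circ s_*\|\le n\sqrt\Delta$.
\end{lem}

\begin{proof}
The last claim follows from the triangle inequality for the $(M^\circ)^{-1}$-norm of $1/\sigma$.

The matrix $M^\circ$ is positive definite with nonpositive off-diagonal entries, so its inverse has nonnegative entries. Hence $(s_*)_v\ge\sigma_v/\Delta$. Every vector $x'$ satisfies $|x'_v|\le\sqrt\Delta\,\sigma_v\|A^\circ x'\|$. Taking $x'=s-s_*$ gives $s_v\ge\sigma_v/(2\Delta)>0$. Taking $x'=|x|$ then gives $\|\xi\|_\infty\le2\Delta^{3/2}\|Ax\|$.

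The replacement changes (\ref{eq:ident}) by $\langle A^\circ(s_*-s),A^\circ(s|\xi|^2)\rangle$. For a row of $A^\circ$, put $p=|\alpha|s_u$ and $q=|\beta|s_v$. Then
\[
p|\xi_u|^2-q|\xi_v|^2=(p|\xi_u|-q|\xi_v|)(|\xi_u|+|\xi_v|)-(p-q)|\xi_u||\xi_v| .
\]
It follows that
\[
\|A^\circ(s|\xi|^2)\|\le2\|\xi\|_\infty\|A^\circ|x|\|+\|\xi\|_\infty^2\|A^\circ s\|\le12n\Delta^4\|Ax\|^2 .
\]
So the change is at most $\frac12\|Ax\|^2$ in modulus.
\end{proof}

\begin{prop}\label{prop:model}
A balanced model of a two-variable matrix $A$ can be computed deterministically in $\Ot(m)$ operations.
\end{prop}

\begin{proof}
Treat each connected component of the variables separately. Apply Lemma~\ref{lem:elim} to $A^\circ$. If some variable is free, back substitution gives a nonzero $s$ with $A^\circ s=0$. By connectedness we may take $s>0$, and (\ref{eq:ident}) is then a balanced model.

Otherwise $U$ is invertible. Put $\sigma_v^2=((U^*U)^{-1})_{vv}$. If the row of $v$ in $U$ is $px_v+qx_{v'}$, then $\sigma_v^2=(1+q^2\sigma_{v'}^2)/p^2$. So $\sigma$ can be computed in linear time.

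Consider the matrices
\[
M_t=M^\circ+t\,U^*U,\qquad t=mn,\ mn/2,\ mn/4,\ \dots,
\]
down to the first $t\le(256m^4n)^{-1}$, followed by $M_0=M^\circ$. There are $O(\ell)$ of them. By Lemma~\ref{lem:elim}(b), consecutive ones are within a factor $2$ of each other, and the first is within a factor $2$ of $mn\,U^*U$. All of them are within a factor $\Delta=m^{O(1)}$ of $U^*U$.

Each $M_t$ is the Gram matrix of the two-variable matrix $A_t$ that stacks $A^\circ$ and $\sqrt t\,U$. By Lemma~\ref{lem:elim}(c), $A_t^\circ$ has the same Gram matrix. So Lemma~\ref{lem:scale} turns one solution of $M_ts=1/\sigma$, with relative error $m^{-O(1)}$, into a balanced model of $A_t$. We may take the real part of the computed solution, since this does not increase the error.

We solve these systems in order, using Lemma~\ref{lem:iter}(a). The first is preconditioned by $mn\,U^*U$, which we invert by substitution. Each later one is preconditioned by the previous balanced model, to which Corollary~\ref{cor:bal} applies. Every system costs $\Ot(m)$ operations. The last solution gives a balanced model of $A$ itself, by Lemma~\ref{lem:scale}.
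\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coord}]
Let $(s,\tilde A)$ be a balanced model of $A$, and let $\tilde P$ be the matrix that Proposition~\ref{prop:bal} gives for $\tilde A$. Put $P=\operatorname{diag}(s)\tilde P$. Then $\sigma_{\min}^2(AP)\ge\frac23\cdot\frac15\ge\frac19$ and $\|AP\|_F^2\le2\|\tilde A\tilde P\|_F^2=\Ot(m)$.
\end{proof}

Proposition~\ref{prop:model}, Corollary~\ref{cor:bal} and Lemma~\ref{lem:iter}(a) now give the following.

\begin{cor}\label{cor:full}
If $A$ is a two-variable matrix with full column rank, then $A^*A$ has a deterministic $\eps$-solver that uses $\Ot(m\log(1/\eps))$ operations.
\end{cor}

\section{General linear systems}\label{sec:gen}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:elim} to $A$. Then $\ker A=\ker U$. Let $A_1$ consist of the columns of $A$ that are not free. It is a two-variable matrix with full column rank and the same range as $A$.

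(a) Use Corollary~\ref{cor:full} to solve $A_1^*A_1x=A_1^*(b-Ax_0)$, and pad the result with zeros. We obtain $x'$ with $\|A(x_0+x'-x_*)\|\le\eps\|A(x_0-x_*)\|$. Each row of $U$ expresses its variable through at most one later variable. So back substitution from the free variables gives a basis of $\ker A$ with disjoint supports. We can therefore project $x'$ onto $(\ker A)^\perp$ in $O(n)$ operations. Adding $x_0$ gives $\tilde x$.

(b) The vector $z_*-z_0$ lies in the range of $A$. So it equals $A_1x$, where $A_1^*A_1x=c_1-A_1^*z_0$ and $c_1$ is the part of $c$ that corresponds to $A_1$. The $A_1^*A_1$-norm of the error in $x$ is the Euclidean norm of the error in $z$, and Corollary~\ref{cor:full} applies.
\end{proof}

The restriction to two unknowns is explained by the following elementary reduction. Kyng and Zhang \cite{KZ} prove much stronger statements of this kind.

\begin{prop}\label{prop:three}
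Suppose that Theorem~\ref{thm:main}(a) holds for matrices with three nonzero entries per row. Then every consistent system with $N$ nonzero coefficients can be solved to relative residual $\eps$ in $N(\log N)^{O(1)}\log(1/\eps)$ operations.
\end{prop}

\begin{proof}
Introduce a variable for each partial sum in each equation. This gives a consistent system of $O(N)$ equations with at most three unknowns each, and its right-hand side has the same norm. Each old residual is a sum of $O(N)$ new ones, and different old equations use disjoint sets of new ones. So relative residual $\Omega(\eps/\sqrt N)$ in the new system is enough.
\end{proof}

\section{Conclusions}

We have shown that least-squares problems with two unknowns per equation can be solved in nearly linear time, with no randomness and no dependence on the condition number. In suitable coordinates, a deterministic row-action method matches the Strohmer--Vershynin bound up to logarithmic factors. Products of reflections, which drive the algorithm of \cite{Shao}, serve here to limit how much the algorithm has to learn.

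Several questions remain. The counting argument uses that the reflections generate permutation matrices with phases. This fails for three unknowns, and we do not know whether the Strohmer--Vershynin bound can be matched deterministically for general sparse rows. Rows that couple two small blocks of unknowns by a unitary matrix look more accessible. It would also be useful to reduce the power of $\log m$ and to analyze the algorithm in finite precision.

\end{document}
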